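\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cD}{\overline{D}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\dd}{\,\mathrm{d}}

\title{The Optimal Zero-Free Disc of the HCIZ Integral}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $r<1/4$ and all large $N$, the HCIZ integral of two $N\times N$
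complex diagonal contractions has no zeros in the disc $|z|\le r$. The
constant $1/4$ is optimal. It follows that the HCIZ free energy converges,
and has a topological expansion to all orders, throughout $|z|<1/4$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
Let $A_N,B_N$ be $N\times N$ complex diagonal matrices. Their
Harish-Chandra-Itzykson-Zuber integral is the entire function
\begin{equation*}
I_N(z)=\int_{U(N)}e^{zN\Tr(A_NUB_NU^{-1})}\dd U,
\end{equation*}
where $\mathrm{d}U$ is the Haar probability measure. The \emph{free energy}
$F_N(z)=N^{-2}\log I_N(z)$, with $F_N(0)=0$, is holomorphic on any disc about
the origin in which $I_N$ has no zeros. For complex data the integral
oscillates, and the main difficulty in its asymptotic analysis is to find
such a disc which does not shrink with $N$.

Suppose that $\|A_N\|,\|B_N\|\le M$ and that the normalized moments of both
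sequences converge. Following work of Itzykson and Zuber \cite{IZ} and Collins
\cite{Collins} on the Maclaurin coefficients of $F_N$, Goulden, Guay-Paquet and
Novak \cite[Theorem 4.1]{GGN} proved that $F_N$ converges for
$|z|<\min\{R,1/(54M^2)\}$, \emph{provided} that $I_N$ has no zeros in $|z|<R$
for large $N$. The limit is a generating function for monotone double Hurwitz
numbers. Their later estimates \cite{GGN2} allow $1/54$ to be replaced by
$2/27$. Novak \cite{Novak1,Novak2} then obtained non-vanishing, together with
the expansion to all orders, for $|z|M^2\le\varepsilon$, where
$\varepsilon\in(0,2/27)$ is not specified. For real data and small coupling, see
\cite{CGM,GN}.

In this paper we determine the optimal disc. We prove that, for each $r<1/4$,
\begin{equation*}
I_N(z)\ne0\quad\text{whenever}\quad |z|\,\|A_N\|\,\|B_N\|\le r
\quad\text{and}\quad N\ge N_0(r)
\end{equation*}
(Theorem \ref{thm:zeros}). We deduce that $F_N$ converges and has a topological
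expansion on all of $|z|<1/(4M^2)$, with no hypothesis on zeros (Theorem
\ref{thm:expansion}). No larger disc is possible, even for real matrices
(Proposition \ref{prop:sharp}).

The proof is a continuity argument in the coupling. We follow a cross-ratio of
HCIZ integrals which, for as long as it is insensitive to individual
eigenvalues, is described by a spectral curve of genus zero. At the first
coupling where this description fails, we linearize the determinantal
identities of Section \ref{sec:identities} and find that the curve must be of
one of two extremal types. Positivity of Pick kernels shows that neither type
occurs below $1/4$.

We write $D_r$ for the open disc of radius $r$ about $0$, and $\|\cdot\|_r$ for
the sup-norm on $D_r$ or $D_r^2$. All constructions below are symmetric in the
two matrices, and we use the mirror image of a statement without comment.

\section{The determinantal identities}\label{sec:identities}

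\subsection{Configurations}
A \emph{configuration} of size $N$ is a triple $c=(t;a,b)$ with $t>0$ and
$a,b\in\cD_1^N$. Put $z_c=t/N$, and let $\tau(c)$ be the value of $I_N(z_c)$ for
the matrices with eigenvalues $a$ and $b$. The HCIZ formula \cite{IZ} reads
\begin{equation*}
\tau(c)=\prod_{p=1}^{N-1}\frac{p!}{t^p}\cdot
\frac{\det(e^{ta_ib_j})}{\prod_{i<j}(a_i-a_j)(b_i-b_j)}.
\end{equation*}
Let $c[b_j\to y]$ be the result of replacing $b_j$ by $y$, and $c+(x,y)$ the
result of appending $x$ to $a$ and $y$ to $b$, with $t$ unchanged. Set $o=(0,0)$
and, for $x,y\in\mathbb C$,
\begin{equation*}
k_c(x,y)=\tau(c+(x,y)),\qquad
h_c(x,y)=\frac{k_c(x,y)\,k_c(0,0)}{k_c(x,0)\,k_c(0,y)}.
\end{equation*}
The identities below are identities of meromorphic functions, so it suffices to
check them for generic $c$.

The Desnanot-Jacobi identity gives
\begin{equation}\label{eq:DJ}
\frac{txy}{N+1}\,\tau(c)\,k_{c+o}(x,y)=k_c(x,y)k_c(0,0)-k_c(x,0)k_c(0,y).
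\end{equation}
Substituting this in the definition of $h_{c+o}$, we get
\begin{equation}\label{eq:schur}
\partial_x\partial_yh_c(o)\,\big(h_c(x,y)-1\big)
=\partial_yh_c(x,0)\,\partial_xh_c(0,y)\,h_{c+o}(x,y).
\end{equation}
Adding a scalar $\epsilon$ to $B$ multiplies $\tau$ by $e^{t\epsilon\Tr A}$.
Hence
\begin{equation}\label{eq:trans}
\Big(\partial_y+\sum_j\partial_{b_j}\Big)\log\frac{k_c(x,y)}{\tau(c)}=tx.
\end{equation}
Put $y=0$ and subtract the case $x=0$. Since $\tau$ is symmetric in $b$, the
result is
\begin{equation}\label{eq:string}
\partial_y\log h_c(x,0)+\sum_j\partial_y\log h_{c[b_j\to0]}(x,b_j)=tx.
\end{equation}
Similarly, translation and scaling of $A$ give
\begin{equation}\label{eq:affine}
\begin{split}
\Big(\partial_x+\sum_i\partial_{a_i}\Big)\log h_c(x,y)&=\partial_x\log h_c(0,y),\\
\Big(x\partial_x+\sum_ia_i\partial_{a_i}\Big)\log h_c(x,y)&=t\partial_t\log h_c(x,y).
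\end{split}
\end{equation}

\subsection{Interpolation}\label{sec:interp}
Let $r_1<r_2$. A function holomorphic and bounded on $D_{r_1}\times D_{r_2}$ and
on $D_{r_2}\times D_{r_1}$ extends to the domain $|x|,|y|<r_2$, $|xy|<r_1r_2$,
with a proportional bound on each compact subset. This follows by taking
weighted geometric means of the two Cauchy estimates for its coefficients. We
refer to it as \emph{interpolation}.

By the symmetry of $\tau$, the function
\begin{equation}\label{eq:sym}
S_j(x;y,b)=\log h_{c[b_j\to b]}(x,y)+\log h_{c[b_j\to0]}(x,b)
\end{equation}
is symmetric in $(y,b)$. So a bound on $\log h_c$ for $|y|<r_2$ which is uniform
in $b_j\in\cD_1$ extends by interpolation to $|y|,|b_j|,|yb_j|<r_2$. In
particular it bounds the derivatives in $b_j$. The same applies to linear
combinations of such functions.

\subsection{An eigenvalue equation}
Let $Z_j(y,b)=\partial_xS_j(0;y,b)$. This differs from
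$\partial_x\log k_{c[b_j\to b]}(0,y)$ by a constant. Define
\begin{equation*}
\gamma_j(y)=\frac{(y-b_j)\,\partial_bZ_j(y,b_j)}{Z_j(y,b_j)-Z_j(b_j,b_j)},\qquad
L_c\phi(y)=\phi'(y)+\sum_j\gamma_j(y)\frac{\phi(y)-\phi(b_j)}{y-b_j}.
\end{equation*}

\begin{lemma}
We have
\begin{gather}
\partial_{b_j}\log\frac{k_c(x,y)}{\tau(c)}
=\frac1{y-b_j}\Big(1-\gamma_j(y)\frac{h_c(x,b_j)}{h_c(x,y)}\Big),\label{eq:db}\\
\partial_y\log k_c(0,y)=\sum_j\frac{\gamma_j(y)-1}{y-b_j},\qquad
L_ch_c(x,\cdot)=tx\,h_c(x,\cdot).\label{eq:eigen}
\end{gather}
\end{lemma}

\begin{proof}
By the HCIZ formula,
$K(x,y)=\frac{t^N}{N!}\prod_i(x-a_i)(y-b_i)\,k_c(x,y)/\tau(c)$ is the
difference between $e^{txy}$ and the linear combination of the $e^{ta_iy}$
which agrees with it at $y=b_1,\dots,b_N$. Therefore
$\partial_{b_j}K(x,y)=-\partial_yK(x,b_j)\ell_j(y)$, where $\ell_j$ is the
combination of the $e^{ta_iy}$ with $\ell_j(b_l)=\delta_{jl}$. This gives
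\eqref{eq:db} with some $\gamma_j$ independent of $x$, and differentiation at
$x=0$ identifies $\gamma_j$. Substituting \eqref{eq:db} in \eqref{eq:trans}
gives \eqref{eq:eigen}.
\end{proof}

\section{Spectral curves}
Fix $z_1\in(0,1/4)$, and define $R>1$ by $4z_1R^3=1$.

\subsection{Definition and geometry}
The large $N$ limits of $h_c$ will be described by the following data.

\begin{definition}
A \emph{spectral curve} consists of a number $z\in[0,z_1]$, probability measures
$\mu,\nu$ on $\cD_1$, and functions $f,g$ holomorphic near $\cD_1$ and vanishing
at $0$, such that $zf(x)g(y)\neq1$ on $\cD_1^2$ and
\begin{equation}\label{eq:curve}
\int\frac{f(x)g'(b)}{1-zf(x)g(b)}\dd\nu(b)=x,\qquad
\int\frac{f'(a)g(y)}{1-zf(a)g(y)}\dd\mu(a)=y.
\end{equation}
These equations force $f$ and $g$ to be univalent. We further require that
$\Re u,\Re v\ge-1/4$ on $\cD_1$, where
\begin{equation*}
u(x)=x\int\Big(\frac{f'(a)}{f(x)-f(a)}-\frac1{x-a}\Big)\dd\mu(a)
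\end{equation*}
and $v$ is defined in the same way from $g$ and $\nu$.
\end{definition}

We put $h(x,y)=1/(1-zf(x)g(y))$. If $z=0$, then $f(x)g(y)=xy$ and $u=v=0$, and
we read $z^{-1}\log h$ as $xy$.

If $z>0$, then $\A=f(\cD_1)$ and $\B=\{1/(zg(y)):y\in\cD_1\}$ are disjoint closed
Jordan domains in the Riemann sphere. Their complement is an open annulus
$\Omega$. Put
\begin{equation}\label{eq:XY}
X(\zeta)=\int\frac{\zeta g'(b)}{1-z\zeta g(b)}\dd\nu(b),\qquad
Y(\zeta)=\frac1z\int\frac{f'(a)}{\zeta-f(a)}\dd\mu(a).
\end{equation}
By \eqref{eq:curve}, $X(f(x))=x$ and $Y(1/(zg(y)))=y$. Thus $X$ is a coordinate
near $\A$ and $Y$ is a coordinate near $\B$. In these two regions respectively,
\begin{equation}\label{eq:local}
zY=\frac{u(X)}X+\int\frac{\mathrm d\mu(a)}{X-a},\qquad
zX=\frac{v(Y)}Y+\int\frac{\mathrm d\nu(b)}{Y-b}.
\end{equation}

\begin{remark}
The description of the large $N$ limit by a pair of functions of the form
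\eqref{eq:local} goes back to Matytsin \cite{Matytsin} and Zinn-Justin
\cite{ZJ}. When $\nu$ is the complex conjugate of $\mu$, it is the description
of a quadrature domain by its Schwarz function, and the threshold $1/4$ has a
counterpart in Sakai's estimates for Hele-Shaw flow \cite{Sakai}.
\end{remark}

\begin{lemma}\label{lem:geom}
Spectral curves have the following properties.
\begin{enumerate}
\item If $z>0$, then $\Re(zXY)\ge1/4$ on $\Omega$, and $X$ takes each value in
$D_{1/(4z)}$ exactly once outside $\B$.
\item The functions $f,g$ extend univalently to $D_{R^3}$, and $zf(x)g(y)\ne1$
when $|x|,|y|,|xy|<R^3$. There is a constant $C_*$, depending only on $z_1$,
such that $z^{-1}\log h$, $u(x)/x$ and $v(y)/y$ are bounded by $C_*-1$ for
$|x|,|y|\le R$.
\item If $z>0$, then $(X,Y)$ is an injective immersion of $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\Re\frac{x}{x-a}\ge\frac12$ for $|a|\le1<|x|$. The inequality
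therefore follows from \eqref{eq:local} and the minimum principle. It shows
that $\liminf|X|\ge1/(4z)$ at $\partial\B$, so all values in $D_{1/(4z)}$ are
taken equally often outside $\B$. The value $0$ is taken once.

(2) We may assume $z>0$. By (1), $f$ and $g$ extend univalently to
$D_{1/(4z)}$. If $zf(x)g(y)=1$, then $f(x)$ lies in neither $\A$ nor $\B$, so
$|xy|\ge1/(4z)$. Normalize $f'(0)=1$. Koebe's quarter theorem gives
$z|g'(0)|\le16$. For small $z$, Koebe's distortion theorem makes $f'$ close to
$1$ on $\cD_1$, and $g'(0)\int f'\dd\mu=1$. So $g'(0)$ is bounded in terms of
$z_1$. The bounds now follow from the compactness of the class of normalized
univalent functions, together with Hurwitz's theorem applied to $1-zfg$.

(3) For small $\epsilon>0$, let $\Omega'$ be the closed annulus in $\Omega$ on
which $|X|,|Y|\ge1+\epsilon$. Let $w$ map it conformally onto a round annulus,
with inner boundary $|X|=1+\epsilon$. For $0\le s\le1$ put $X_s=w(X/w)^s$ and
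$Y_s=w^{-1}(wY)^s$. The minimum of $|X_s|$ is attained exactly on the inner
boundary, where $X_s$ is injective with nonzero derivative. The same holds for
$Y_s$ on the outer boundary. Hence the holomorphic map
\begin{equation*}
(w,w')\mapsto\Big(\frac{X_s(w)-X_s(w')}{w-w'},\frac{Y_s(w)-Y_s(w')}{w-w'}\Big)
\end{equation*}
has no zeros on the boundary of $\Omega'\times\Omega'$. Its zeros are thus finite
in number, and their total multiplicity is independent of $s$. There are none
when $s=0$.
\end{proof}

\subsection{Rigidity}

\begin{lemma}\label{lem:rigid}
Let $\dot f,\dot g$ be holomorphic near $\cD_1$ and vanish at $0$. Put
$e=(\dot f(x)g(y)+f(x)\dot g(y))h$. If $\int\partial_ye(x,b)\dd\nu(b)$ and
$\int\partial_xe(a,y)\dd\mu(a)$ vanish identically, then $e=0$.
\end{lemma}

\begin{proof}
If $z=0$, the hypotheses make $\dot f,\dot g$ linear. Then $e$ is a multiple of
$xy$, and so $e=0$.

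Let $z>0$. Replace $f,g$ by $f+\epsilon\dot f$, $g+\epsilon\dot g$ in
\eqref{eq:XY}, and let $\dot X,\dot Y$ be the derivatives at $\epsilon=0$. The
hypotheses say that \eqref{eq:curve} persists to first order. So
$\dot X=-\dot fX'$ near $\A$, and there
\begin{equation*}
\dot X\dd Y-\dot Y\dd X=-(\dot Y+\dot fY')\dd X.
\end{equation*}
The bracket is the first variation of $u(x)/(zx)$, which is holomorphic on $\A$.
By symmetry, the form on the left extends holomorphically to the whole sphere,
so it vanishes. By Lemma \ref{lem:geom}(3), $\dot X/X'=\dot Y/Y'$ is a
holomorphic vector field on $\Omega$. It extends to the sphere and vanishes at
$0$ and $\infty$, so it is a multiple of $\zeta\partial_\zeta$. Thus
$\dot f=Cf$ and $\dot g=-Cg$.
\end{proof}

\section{Non-existence of extremal curves}
In this section we fix a spectral curve with $z>0$. Recall that $z<1/4$.

\subsection{Contact at a boundary point}
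Put
\begin{equation*}
\kappa(\zeta)=\frac{f'(1)}{f(1)-\zeta},\qquad
\phi=\kappa-\frac12\,\frac{1+X}{1-X}.
\end{equation*}
By Lemma \ref{lem:geom}(1), $\phi$ is holomorphic outside $\B$. We regard
$\kappa$ and $\phi$ as functions of $x$ on $\A$, and write $\kappa_B(y)$ for
$\kappa$ as a function of $y$ on $\B$.

\begin{proposition}\label{prop:boundary}
The following cannot all hold: $\Re u(1)=-1/4$; $\Re\phi$ attains its minimum
over $\cD_1$ at every point of $\supp\mu$; and $\Re\kappa_B$ attains its maximum
over $\cD_1$ at every point of $\supp\nu$.
\end{proposition}

\begin{proof}
Suppose they do. Add a constant to $\kappa$, and hence to $\phi$, so that the
minimum of $\Re\phi$ is $0$. Since $\kappa_B$ is not constant, $\nu$ is supported
on the unit circle, and $\mathrm dn=b\kappa_B'(b)\dd\nu$ is a positive measure.
Let $\lambda$ be its mass.

Write $\langle G\rangle=\frac1{2\pi i}\oint G\dd\kappa$, along a loop in $\Omega$
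winding once around $\A$. A residue at $x=1$ gives $\langle X\rangle=1$.
Residues in $\B$ give $\langle1\rangle=\langle Y\rangle=0$ and
$\langle zXY^j\rangle=-\int b^{j-1}\dd n$. The cases $j=0$ and $j=2$ are complex
conjugate, so
\begin{equation*}
\langle zXY\rangle=-\lambda,\qquad\langle XY^2\rangle=1.
\end{equation*}
Both $\langle z(1-X)Y\rangle$ and $\frac z{2\pi i}\oint\kappa\,(Y\dd X+X\dd Y)$
thus equal $\lambda$. Evaluating them by \eqref{eq:local}, we obtain
\begin{equation}\label{eq:b1}
\int(1-a)\phi'(a)\dd\mu=\lambda+u(1),\qquad
\int\kappa_B\dd\nu=\int\phi\dd\mu-\tfrac12-u(1)-\lambda.
\end{equation}
We also claim that
\begin{equation}\label{eq:b2}
\iint(1-a)(1-a')\kappa'(a)\kappa'(a')
\frac{\phi(a)-\phi(a')}{\kappa(a)-\kappa(a')}\dd\mu\dd\mu
=\langle zXY\rangle^2-\langle z^2XY^2\rangle,
\end{equation}
where the right side equals $\lambda^2-z^2$. Indeed, keep $f$ fixed, take
$X=f^{-1}$ near $\A$, and define $Y$ by \eqref{eq:XY} for an arbitrary $\mu$.
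Both sides of \eqref{eq:b2} are then weakly continuous in $\mu$, so we may
assume $1\notin\supp\mu$. In that case
$\tilde Y=z(Y-Y(f(1)))$ equals $\int\kappa'(a)(\kappa-\kappa(a))^{-1}\dd\mu$.
Taking residues in $\A$ shows that
$\langle(1-X)\tilde Y\rangle^2-\langle X\tilde Y^2\rangle$ is the left side of
\eqref{eq:b2}, and expanding it shows that it is the right side.

If $\phi$ is constant, \eqref{eq:b1} and \eqref{eq:b2} give $z=\lambda=1/4$,
which is false. So $\mu$ is supported on the unit circle, and $a\phi'(a)\le0$ on
its support. There $p(a)=(1-a)^2\kappa'(a)$ equals $1+|1-a|^2|\phi'(a)|$, and the
real part of the first identity in \eqref{eq:b1} reads
\begin{equation*}
\int(p-1)\dd\mu=2\lambda-\tfrac12.
\end{equation*}
The second identity gives $\Re\kappa<0$ on $\B$. Hence $\phi$ is holomorphic on
the closed half-plane $\Re\kappa\ge0$, including $\kappa=\infty$. We have
$\Re\kappa>0$ in the interior of $\A$, so on the boundary line $|X|\ge1$ and
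$\Re\phi\ge0$. Thus $\Re\phi\ge0$ on the half-plane. By Pick's theorem, the
kernel
\begin{equation*}
M(x,x')=\frac{\phi(x)+\overline{\phi(x')}}
{(1-x)(1-\bar x')(\kappa(x)+\overline{\kappa(x')})}
\end{equation*}
is positive semidefinite on $D_1$, and by radial limits on $\supp\mu$. There
$|1-a|^2M(a,a)=1-1/p(a)$. Put
$[\xi,\eta]=\iint\xi(a)\overline{\eta(a')}p(a)p(a')M(a,a')\dd\mu\dd\mu$. The left
side of \eqref{eq:b2} is $-[1,a]$. Consequently
\begin{equation*}
4(\lambda^2-z^2)\le[1-a,1-a]\le\Big(\int\sqrt{p(p-1)}\dd\mu\Big)^2
\le(2\lambda+\tfrac12)(2\lambda-\tfrac12).
\end{equation*}
This gives $z\ge1/4$, a contradiction.
\end{proof}

\subsection{Contact with two concentric circles}

\begin{proposition}\label{prop:node}
There is no M\"obius map $\omega$ and number $\rho=e^{-\lambda}\in(0,1)$ such
that the functions
\begin{equation*}
\alpha(x)=\omega(f(x)),\qquad\beta(y)=\frac1{\rho\,\omega(1/(zg(y)))}
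\end{equation*}
have modulus at most $1$ on $\cD_1$, have modulus $1$ on $\supp\mu$ and
$\supp\nu$ respectively, and satisfy
\begin{equation}\label{eq:node}
\int\frac{\alpha'}\alpha\dd\mu=\int\frac{\beta'}\beta\dd\nu=0,\qquad
\int\frac{a\alpha'}\alpha\dd\mu=\int\frac{b\beta'}\beta\dd\nu=\lambda.
\end{equation}
\end{proposition}

\begin{proof}
Suppose otherwise, and from now on let $\zeta$ denote the coordinate $\omega$.
Then $|\zeta|\le1$ on $\A$ and $|\zeta|\ge1/\rho$ on $\B$. Both $\mu$ and $\nu$
are supported on the unit circle. By \eqref{eq:node},
$\mathrm dm=\frac{a\alpha'}{\lambda\alpha}\dd\mu$ and
$\mathrm dn=\frac{b\beta'}{\lambda\beta}\dd\nu$ are probability measures of mean
zero. By \eqref{eq:local} and Liouville's theorem,
\begin{equation}\label{eq:cauchy}
X(\zeta)=x_0+\frac\lambda z\int\frac{\bar b\dd n(b)}{1-\rho\zeta\beta(b)},\qquad
Y(\zeta)=y_0+\frac\lambda z\int\frac{\bar a\dd m(a)}{1-\alpha(a)/\zeta}
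\end{equation}
for constants $x_0,y_0$. So $(X,Y)=(x_0,y_0)$ at both $\zeta=0$ and
$\zeta=\infty$.

If $\infty\notin\B$, Lemma \ref{lem:geom}(1) gives $|x_0|>1$. Both points then
lie in $\Omega$, contrary to Lemma \ref{lem:geom}(3). So $\infty\in\B$, and
likewise $0\in\A$. Since $z|x_0y_0|<1/4$, neither point is on $\partial\Omega$.
By symmetry we may assume $|y_0|\le|x_0|=r<1$.

\smallskip\noindent\emph{Step 1: a Pick operator.}
On $|\zeta|=1$ we have $|X|\ge1$. Hence
$\vartheta=\zeta(1-\bar x_0X)/(X-x_0)$ is holomorphic and bounded by $1$ on
$|\zeta|\le1$. With subscripts denoting values at two points,
\begin{equation*}
(1-r^2)\frac{1-X_1\bar X_2}{1-\zeta_1\bar\zeta_2}
=(1-\bar x_0X_1)(1-x_0\bar X_2)
-(X_1-x_0)(\bar X_2-\bar x_0)
\frac{1-\vartheta_1\bar\vartheta_2}{1-\zeta_1\bar\zeta_2}.
\end{equation*}
Let $\Pi$ be the self-adjoint operator on $L^2(m)$ with the continuous kernel
$(1-a\bar a')/(1-\alpha(a)\overline{\alpha(a')})$, whose diagonal is
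$\alpha/(a\alpha')$. Let $\one,\ba$ be the orthonormal functions $1,a$, and let
$V$ be multiplication by $\alpha$. By the theorems of Pick and Mercer,
\begin{equation}\label{eq:Pi}
\Pi\le\xi\xi^*\ \text{ for }\ \xi=\frac{\one-\bar x_0\ba}{\sqrt{1-r^2}},\qquad
\Tr\Pi=\frac1\lambda.
\end{equation}
In particular $\Pi\le0$ on $\{\one,\ba\}^\perp$, so
$\langle\Pi\one,\one\rangle+\langle\Pi\ba,\ba\rangle\ge1/\lambda$. Symmetrizing
the double integral gives
$\langle\Pi\one,\one\rangle-\langle\Pi\ba,\ba\rangle
=\frac12\iint|1-a\bar a'|^2\dd m\dd m=1$. Thus $\Pi$ has exactly one positive
eigenvalue $\Lambda$, which is simple, and a unit eigenvector $E$ satisfies
\begin{equation}\label{eq:Lambda}
\frac{1+\lambda}{2\lambda}\le\langle\Pi\one,\one\rangle
\le\Lambda|\langle\one,E\rangle|^2,\qquad\Lambda\le\frac{1+r^2}{1-r^2}.
\end{equation}

Next consider $\frac1{2\pi i}\oint X(Y-y_0)^2\dd\zeta/\zeta$, along a circle in
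$1<|\zeta|<1/\rho$. Residues in $\A$ and \eqref{eq:cauchy} give
$\lambda^2z^{-2}\langle\Pi\one,\ba\rangle$. Residues in $\B$ give
$\lambda z^{-1}\int\bar b(b-y_0)^2\dd n=-2\lambda y_0/z$. So
$\langle\Pi\one,\ba\rangle=-2zy_0/\lambda$. Test \eqref{eq:Pi} on
$\one+\eta\ba$, where $|\eta|=1$ and $\eta x_0=r$. This yields
\begin{equation}\label{eq:r}
1-4zr\le\lambda\,\frac{1-r}{1+r}.
\end{equation}
As $4z<1$, we get $\lambda\ge1+r$. In particular $\rho\le1/e$.

\smallskip\noindent\emph{Step 2: a factorization.}
Let $\K:L^2(n)\to L^2(m)$ have kernel $1/(1-\rho\alpha(a)\beta(b))$. Let
$U_A,U_B$ be the unitary operators of multiplication by $\bar a\alpha$ and
$\bar b\beta$, and let ${}^T$ denote the transpose. Taking divided differences
of $X$ in \eqref{eq:cauchy} shows that $\Pi=(\lambda\rho/z)\K U_B\K^TU_A$. Put
$\cC=(\lambda\rho/z)^{1/2}U_A^{1/2}\K U_B^{1/2}$. Then
$\cC\cC^T=U_A^{1/2}\Pi U_A^{-1/2}$ is both symmetric and self-adjoint, hence
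real. So is $\cC^T\cC$, by symmetry.

We may therefore take $e=U_A^{1/2}E$ real. The function
$e'=\Lambda^{-1/2}\cC^Te$ is an eigenvector of $\cC^T\cC$ for the simple
eigenvalue $\Lambda$, and $\int e'^2\dd n=1$. So $e'$ is real too. It follows
that $\cC^*e=\sqrt\Lambda e'$ and $\cC e'=\sqrt\Lambda e$. Hence $s=\|\K^*E\|$
is a singular value of $\K$, and
\begin{equation}\label{eq:z}
z=\lambda\rho s^2/\Lambda.
\end{equation}
The operator $\cC_1=\cC-\sqrt\Lambda\,ee'^T$ satisfies
$\Tr\cC_1\cC_1^T=1/\lambda-\Lambda$, and its squared Hilbert-Schmidt norm is
$\|\cC\|_2^2-\Lambda$. Therefore
\begin{equation}\label{eq:HS}
\frac{\|\K\|_2^2}{s^2}\ge1+\delta,\qquad\text{where}\quad
\delta=1-\frac1{\lambda\Lambda}\ge\frac{\lambda-1}{\lambda+1}.
\end{equation}

We claim that $s=\|\K\|$. The kernel of $(1-\rho^2)\K$ is $1$ plus a kernel of
constant modulus $\rho$. So $(1-\rho^2)s\ge|\langle\one,E\rangle|-\rho$, and all
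singular values but the first are at most $\rho/(1-\rho^2)$. Suppose that
$s\ne\|\K\|$. Then $|\langle\one,E\rangle|\le2\rho$. Since
$\Lambda\ge1/\lambda$, we also have $4z\le4\lambda^2\rho^3/(1-\rho^2)^2<0.27$.
By \eqref{eq:Lambda} and \eqref{eq:r}, $\Lambda\le1/(1-r)\le(1+\lambda)/1.46$.
Now \eqref{eq:Lambda} gives $\lambda e^{-2\lambda}>0.18$, which is false for
$\lambda\ge1$. This proves the claim.

For $|\eta|=1$ we have
$2\Re(1-\rho\eta)^{-1}=1+(1-\rho^2)|1-\rho\eta|^{-2}$. Hence
\begin{equation}\label{eq:s}
2s\ge2\Re\langle\K\one,\one\rangle=1+(1-\rho^2)\|\K\|_2^2.
\end{equation}

\smallskip\noindent\emph{Step 3: the case $\lambda\ge9/8$.}
Here $\rho^2\le0.1054$. Put $w=1/s-1>-1$. By \eqref{eq:HS} and \eqref{eq:s},
\begin{equation*}
1-w^2\ge(1-\rho^2)(1+\delta).
\end{equation*}
This has three consequences. First, $\delta<0.12$, so $\lambda<2$ and
$\lambda^2\rho>0.41$. Second, since $\delta\ge1/17$, we have $w\le0.23$. Third,
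$1-\delta\ge0.882+1.118w^2$. By \eqref{eq:z},
\begin{equation*}
z=\lambda^2\rho\,\frac{1-\delta}{(1+w)^2}
\ge0.41\cdot\frac{0.882+1.118w^2}{(1+w)^2}\ge0.41\cdot0.62>\frac14,
\end{equation*}
because the last fraction decreases on $(-1,0.23]$.

\smallskip\noindent\emph{Step 4: the case $1\le\lambda\le9/8$.}
Here $r\le1/8$. Put $p=\langle V\one,\one\rangle$ and
$q=\langle V\one,\ba\rangle$, so that $|p|^2+|q|^2\le1$. Test the identity
$\Pi-V\Pi V^*=\one\one^*-\ba\ba^*$ on $V\one$ and use \eqref{eq:Pi}. We get
\begin{equation*}
\frac{17}{18}\le\langle\Pi\one,\one\rangle
\le\frac{|p-x_0q|^2}{1-r^2}-|p|^2+|q|^2=\frac{|q-\bar x_0p|^2}{1-r^2}.
\end{equation*}
Thus $\sqrt{1-|p|^2}+|p|/8>0.964$, which forces $|\int\alpha\dd m|=|p|<0.41$.
Since $|y_0|\le1/8$, we have $|\int\beta\dd n|<0.41$ in the same way. Jensen's
inequality now gives $\|\K\|_2^2\ge(1+\rho^2+0.34\rho)^{-1}$. By \eqref{eq:s}
and $\rho\le1/e$, we obtain $s>0.842$. Finally $\lambda\rho>0.365$ and
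$\Lambda\le65/63$, so
\begin{equation*}
z>0.365\cdot0.842^2\cdot\frac{63}{65}>\frac14.
\end{equation*}
Both cases contradict $z<1/4$.
\end{proof}

\section{Non-vanishing of the HCIZ integral}

\begin{theorem}\label{thm:zeros}
For every $r<1/4$ there is an $N_0$ such that $I_N(z)\ne0$ whenever $N\ge N_0$,
$|z|\le r$ and $\|A_N\|,\|B_N\|\le1$.
\end{theorem}

The proof occupies this section. We take $z_1\in(r,1/4)$. The phase of $z$ can
be absorbed in $A_N$, so it is enough to consider configurations.

\subsection{The critical coupling}
A \emph{neighbour} of $c$ is a configuration obtained from it by replacing one
entry with any point of $\cD_1$, or by adding a pair in $\cD_1^2$. Thus $c$ is
its own neighbour.

\begin{definition}
The pair $(N,t)$ is \emph{good} if the following hold for every configuration
$c=(t;a,b)$ of size $N$ and every neighbour $c'$ of $c$.
\begin{itemize}
\item[(G1)] On $\cD_R^2$, $k_{c'}$ has no zeros and
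$|\partial_x\log k_{c'}|,|\partial_y\log k_{c'}|<C_*N$.
\item[(G2)] On $\cD_1$, $\Re\,x\partial_x\log k_c(x,0)>-N/4$ and
$\Re\,y\partial_y\log k_c(0,y)>-N/4$.
\item[(G3)] $\|\log h_c\|_R<C_*z_c$.
\item[(G4)] $\|\log h_{c'}-\log h_c\|_R<z_cN^{-1/2}$.
\end{itemize}
\end{definition}

For large $N$, all $t\le N^{-4}$ are good. Indeed, on $D_{2R}^2$ we then have
\begin{equation*}
\log k_c=\frac t{N+1}\Big(x+\sum a_i\Big)\Big(y+\sum b_j\Big)+O(t^2N^2),
\end{equation*}
so that $z_c^{-1}\log h_{c'}=xy+O(1/N)$.

Let $t_N$ be the supremum of those $t\le z_1N$ for which $(N,t')$ is good
whenever $0<t'\le t$. Call a configuration of size $N$ \emph{admissible} if
$t\le t_N$. By (G1), symmetry and scaling, $\log|k_{c'}|$ stays bounded on
$\cD_R^2$ as $t\uparrow t_N$. So $k_{c'}$ has no zeros there when $t=t_N$, and
admissible configurations satisfy (G1)--(G4) with weak inequalities. If
$t_N<z_1N$, then by compactness one of these is an equality for some
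configuration with $t=t_N$.

Theorem \ref{thm:zeros} follows from (G1) if $t_N=z_1N$ for all large $N$.
\emph{We assume from now on that $t_N<z_1N$ infinitely often.} Put
$\ell_N=\log(N/t_N)$ and $\theta=\limsup\ell_N/\log N\in[0,5]$. The next lemma is
the classical selection of P\'olya peaks.

\begin{lemma}\label{lem:peak}
There is a sequence of $N\to\infty$ along which $t_N<z_1N$ and, for every fixed
$m\in\mathbb Z$,
\begin{equation*}
\liminf N\log(t_{N+m}/t_N)\ge(1-\theta)m.
\end{equation*}
If $\theta>0$, then also $t_N/N\to0$ along this sequence.
\end{lemma}

\begin{proof}
Fix a small $\eta>0$. Let $N_1\to\infty$ through values with $t_{N_1}<z_1N_1$
and $\ell_{N_1}/\log N_1\to\theta$. Choose $N$ to maximize
$\ell_N-\theta\log N-\eta|\log(N/N_1)|$. Comparison with $N_1$ gives
\begin{equation*}
\ell_N\ge\ell_{N_1}+\theta\log(N/N_1)+\eta|\log(N/N_1)|.
\end{equation*}
Hence $N\to\infty$, with $\ell_N\ge\ell_{N_1}$ if $\theta=0$ and
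$\ell_N\to\infty$ if $\theta>0$. Comparison with $N+m$ gives the required
inequality up to an error $\eta|m|$. Now let $\eta\to0$ slowly.
\end{proof}

\subsection{Passage to the limit}
Given a spectral curve, put
\begin{equation*}
\gamma(b,y)=\frac{g'(b)(y-b)}{g(y)-g(b)},\qquad
L\phi(y)=\int\gamma(b,y)\frac{\phi(y)-\phi(b)}{y-b}\dd\nu(b).
\end{equation*}

\begin{lemma}\label{lem:limit}
Every sequence of admissible configurations $c$ with $N\to\infty$ has a
subsequence along which $z_c$ and the empirical measures of $a$ and $b$ converge
to the data $z,\mu,\nu$ of a spectral curve, and the following hold uniformly
over the neighbours $c'$ of $c$.
\begin{enumerate}
\item If $|x|\le R^2$, and $\phi$ is holomorphic near $\cD_{\sqrt R}$ with
$\phi(0)=0$, then
\begin{equation*}
\|\phi\|_{\sqrt R}\le\frac CN\|(L_{c'}-tx)\phi\|_{\sqrt R},\qquad
\|\phi\|_{\sqrt R}\le C\|(L-zx)\phi\|_{\sqrt R}.
\end{equation*}
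\item We have $h_{c'}-1=O(z_c)$ on $D_{R^2}\times D_{\sqrt R}$, and
$z_c^{-1}\log h_{c'}\to z^{-1}\log h$ locally uniformly on $D_{R^{5/4}}^2$.
\item The coefficients of $L_{c'}$ satisfy $\gamma_j-\gamma(b_j,\cdot)\to0$ on
$\cD_R$, uniformly in $j$. Moreover $N^{-1}\partial_y\log k_{c'}\to v(y)/y$
uniformly on $\cD_R^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (G3) we may assume that $z_c$ and the empirical measures converge, and that
$(h_c-1)/z_c\to H$ locally uniformly on $D_R^2$. By (G4), the limit is unchanged
if we replace boundedly many entries of $c$ and possibly add a pair. From
\eqref{eq:string} we get
\begin{equation*}
\int\frac{\partial_yH(x,b)}{1+zH(x,b)}\dd\nu(b)=x.
\end{equation*}
So $\partial_xH(0,y)$ is not identically zero, and neither is
$\partial_yH(x,0)$. Now \eqref{eq:schur} shows that
$\partial_x\partial_yH(o)\ne0$ and that $H=f(x)g(y)(1+zH)$ for some $f,g$
vanishing at $0$. Hence $1+zH=1/(1-zfg)$ and \eqref{eq:curve} holds on $D_R$.
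In particular $f$ and $g$ are univalent there.

By \eqref{eq:sym} and interpolation, $Z_j(y,b)/z_c\to f'(0)(g(y)+g(b))$ locally
uniformly on $|y|,|b|,|yb|<R$. Thus $\gamma_j-\gamma(b_j,\cdot)\to0$ on
$\cD_{\sqrt R}$. By \eqref{eq:eigen} and (G2), $\Re u,\Re v\ge-1/4$ on $\cD_1$.
So we have a spectral curve.

We prove (1). At a point $y$ of the circle $|y|=\sqrt R$ where $|\phi|$ is
maximal, $y\phi'(y)/\phi(y)\ge0$. By Lemma \ref{lem:geom}(1), or directly if
$z=0$,
\begin{equation*}
\Re\frac1N\sum_j\frac{y\gamma_j(y)}{y-b_j}\ge\frac14-o(1),
\qquad\text{while}\quad z_c|xy|\le z_1R^{5/2}<\frac14.
\end{equation*}
Taking the real part of $y(L_{c'}-tx)\phi/(N\phi)$ at this point gives
\begin{equation*}
\|\phi\|_{\sqrt R}\le\frac CN\|(L_{c'}-tx)\phi\|_{\sqrt R}+C\|\phi\|_1.
\end{equation*}
If the first estimate in (1) failed, Montel's theorem would therefore give a
nonzero $\phi$ on $D_{\sqrt R}$ with $\phi(0)=0$ and $L\phi=zx\phi$, for some
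$|x|\le R^2$. In the variable $\eta=g(y)$ this equation reads
\begin{equation*}
\Big(\int\frac{g'(b)\dd\nu(b)}{\eta-g(b)}-zx\Big)\phi
=\int\frac{g'(b)\phi(b)\dd\nu(b)}{\eta-g(b)}.
\end{equation*}
The bracket has exactly one zero on the sphere outside $g(\cD_1)$, again by
Lemma \ref{lem:geom}(1) or directly. So $\phi$ is a rational function of $\eta$
with at most one pole. If $zx=0$, the zero is at $\infty$, where the right side
vanishes, so $\phi$ has no pole. If $zx\ne0$, then $\phi$ vanishes at both $0$
and $\infty$. Either way $\phi=0$. This proves the first estimate, and the second
is its limit.

Apply (1) to $(L_{c'}-tx)(h_{c'}-1)=tx$, for those $x$ with $k_{c'}(x,0)\ne0$.
This gives the bound in (2), the remaining $x$ being removable singularities.
The convergence in (2) follows from the mirror bound, interpolation and
Vitali's theorem. We may now repeat the argument for $\gamma_j$ with $R^{5/4}$
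in place of $R$. Together with \eqref{eq:eigen}, this gives (3).
\end{proof}

For each $N$ in the sequence of Lemma \ref{lem:peak}, choose a configuration $c$
with $t=t_N$ at which equality occurs, and apply Lemma \ref{lem:limit}. By the
choice of $C_*$, for large $N$ the equality is not in (G1) or (G3).

Suppose that it is infinitely often in (G2), say in the first inequality. It
occurs on $|x|=1$, and by rotating $a$ and $b$ in opposite directions we may
assume that it occurs at $x=1$. Then $\Re u(1)=-1/4$, so $z>0$. The real part of
$\partial_x\log k_c(1,0)$ cannot decrease when an entry of $c$ is moved. We use
the notation of Proposition \ref{prop:boundary}. If $a_i$ is moved to $x$, the
mirror image of \eqref{eq:db}, applied to $c[a_i\to1]$, shows that this quantity
is a term independent of $x$ plus
\begin{equation*}
\frac1{x-1}-\frac{f'(1)}{f(x)-f(1)}+o(1)=\phi(x)-\tfrac12+o(1).
\end{equation*}
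If $b_j$ is moved to $y$, it is a term independent of $y$ plus
\begin{equation*}
\partial_x\log h_{c[b_j\to0]}(1,y)=-\kappa_B(y)+o(1).
\end{equation*}
Every point of $\supp\mu$ or $\supp\nu$ is a limit of entries, so this
contradicts Proposition \ref{prop:boundary}.

It remains to exclude equality in (G4).

\subsection{Linearization}
Let equality hold in (G4) with $c'=Tc$, where $T$ moves one entry or adds a
pair. Put $\varepsilon=z_cN^{-1/2}$. Consider admissible configurations
$\tilde c$ obtained from $c$ by moving, adding or deleting boundedly many
entries, other than the one moved by $T$, and multiplying $t$ by $1+O(1/N)$.

All of these have the same limit curve as $c$. For changes of entries this
follows from (G4). For changes of $t$ it follows from \eqref{eq:affine}, since
$\partial_{a_i}\log h_{\tilde c}=o(z_c)$ by (G4) and Section \ref{sec:interp}.
Define
\begin{equation*}
\delta(\tilde c)=\varepsilon^{-1}(\log h_{T\tilde c}-\log h_{\tilde c}).
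\end{equation*}
Then $\|\delta(c)\|_R=1$ and $\|\delta(\tilde c)\|_R\le1+o(1)$.

By \eqref{eq:sym} and interpolation, the coefficients $\gamma_j$ of
$L_{\tilde c}$ and $L_{T\tilde c}$ differ by $O(N^{-1/2})$ on $\cD_{\sqrt R}$,
apart from at most one term belonging to the entry moved or added by $T$. By
\eqref{eq:eigen},
\begin{equation}\label{eq:lin}
(L_{\tilde c}-tx)(h_{T\tilde c}-h_{\tilde c})
=(L_{\tilde c}-L_{T\tilde c})(h_{T\tilde c}-1)=O(N\varepsilon)
\end{equation}
on $D_{R^2}\times D_{\sqrt R}$. Lemma \ref{lem:limit}(1) and interpolation show
that $\delta(\tilde c)$ is bounded on compact subsets of $D_{R^{5/4}}^2$. So the
$\delta(\tilde c)$ lie in a compact subset of the Banach space $\mathcal H$ of
functions continuous on $\cD_R^2$ and holomorphic inside. By Section
\ref{sec:interp} they are uniformly Lipschitz in each entry. By
\eqref{eq:affine} they are uniformly Lipschitz in $N\log t$.

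A \emph{site} is a triple $\sigma=(\mathsf a,\mathsf b,s)$ of the following
kind. The first two components are finite formal integer combinations of points
$[x]$ of $\cD_1$, of the same total weight $m$, with negative coefficients only
at points of $\supp\mu$ and $\supp\nu$ respectively. The third is a real number
$s\le(1-\theta)m$. Sites form a commutative monoid $\Sigma$ under addition.

We realize a site by adding to $c$ the points with positive coefficients,
deleting entries which converge to the points with negative coefficients, and
setting $t=\min\{t_Ne^{s/N},t_{N+m}\}$. The resulting $\tilde c$ is admissible,
and $N\log(t/t_N)\to s$ by Lemma \ref{lem:peak}. By the Arzel\`a-Ascoli theorem
and a diagonal argument, $\delta(\tilde c)$ converges along a subsequence to
$d_0(\sigma)$ for every site $\sigma$, independently of the realization. The
function $d_0:\Sigma\to\mathcal H$ is bounded, and $\|d_0(0)\|_R=1$.

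Let $\mathcal V\ne0$ be the linear span of the translates of $d_0$, with norm
$\|d\|=\sup_\sigma\|d(\sigma)\|_R$. Let $E_{xy}$ denote the operation of adding
the pair $(x,y)$, and put $\Delta_{xy}=E_{xy}-E_{x0}-E_{0y}+E_{00}$.

\begin{lemma}\label{lem:linear}
Every $d\in\mathcal V$ has the following properties and their mirror images. The
identities hold whenever the triples involved are sites.
\begin{enumerate}
\item Each $d(\sigma)$ extends holomorphically to $D_{R^{9/8}}^2$. For
$a\in\supp\mu$, the map $x\mapsto d(\sigma+[x]-[a])\in\mathcal H$ extends
holomorphically to $D_{R^{1/16}}$; we write $\partial_ad(\sigma)$ for its
derivative at $a$. Both extensions are bounded by $C\|d\|$.
\item $\int\partial_ad\dd\mu(a)=0$ and $\int a\,\partial_ad\dd\mu(a)=\partial_sd$.
\item $\Delta_{xy}d=(h(x,y)-1)(E_{xy}-1)(E_{00}-1)d$ for $x,y\in\cD_1$.
\item $\int\partial_yd(\sigma+[0]-[b])(x,b)\dd\nu(b)=0$.
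\item $d(\sigma)-zfg\,E_{00}d(\sigma)=\dot f(x)g(y)+f(x)\dot g(y)$ for some
$\dot f,\dot g$ holomorphic on $D_R$ and vanishing at $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Divide \eqref{eq:lin} by $N\varepsilon$ and pass to the limit. By linearity,
every $d\in\mathcal V$ satisfies
\begin{equation*}
(L-zx)(h\,d(\sigma))=-\int\dot\gamma(b,y)\frac{H(x,y)-H(x,b)}{y-b}\dd\nu(b)
\end{equation*}
for $|x|<R^2$ and $|y|\le\sqrt R$, where $H=fgh$. Here $\dot\gamma(b,\cdot)$ is
the first variation of the formula defining $\gamma_j$, at $b_j=b$, when
$Z_j/z_c$ is varied by the symmetric function
\begin{equation*}
(y,b')\mapsto\partial_xd(\sigma+[b']-[b])(0,y)+\partial_xd(\sigma+[0]-[b])(0,b').
\end{equation*}
By interpolation, $|\dot\gamma|\le C\|d\|$. The second estimate in Lemma
\ref{lem:limit}(1) and interpolation give the first extension in (1). Section
\ref{sec:interp} then gives the second.

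It is enough to prove the remaining statements for $d_0$. Statements (2), (4)
and (5) come from \eqref{eq:affine}, \eqref{eq:string} and \eqref{eq:schur}, by
subtracting the identity for $\tilde c$ from that for $T\tilde c$. In (2) and
(4) we divide by $N\varepsilon$. The entry moved or added by $T$ contributes
$O(z_c)=o(N\varepsilon)$, and the sums converge to integrals by equicontinuity.

For (3), note that $\log h_c(x,y)=\Delta_{xy}\log\tau(c)$. By \eqref{eq:DJ}, for
$xy\ne0$,
\begin{equation*}
(E_{xy}-1)(E_{00}-1)\log\tau(c)=\log\frac{N+1}{txy}+\log\Big(1-\frac1{h_c(x,y)}\Big).
\end{equation*}
Take this identity at $\tilde c$, apply $(T-1)\Delta_{x'y'}$ with
$x',y'\in\cD_1$, and multiply by $(h_{\tilde c}(x,y)-1)/\varepsilon$. The left
side converges to the right side of (3), evaluated at $(x',y')$. Since
$\varepsilon=o(|h_{\tilde c}(x,y)-1|)$, the right side converges to
$(\Delta_{x'y'}d_0)(x,y)$. This equals $(\Delta_{xy}d_0)(x',y')$, because
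$\Delta_{xy}$ and $\Delta_{x'y'}$ commute.
\end{proof}

\subsection{A joint eigenvector}
Any finite family of commuting bounded operators on a nonzero complex Banach
space has a joint approximate eigenvalue \cite{SZ}. By compactness the same is
true of an arbitrary commuting family, with a net of approximate eigenvectors.
Apply this to the translations by $\sigma\in\Sigma$, which are contractions of
the completion of $\mathcal V$. We obtain a multiplicative function
$\chi:\Sigma\to\cD_1$ with $\chi(0)=1$, and a net of unit vectors
$d_\iota\in\mathcal V$, such that
$\|d_\iota(\sigma+\cdot)-\chi(\sigma)d_\iota\|\to0$ for each $\sigma$.

Choose $\sigma_\iota$ with $\|d_\iota(\sigma_\iota)\|_R\ge1/2$. By Lemma
\ref{lem:linear}(1), a subnet of $d_\iota(\sigma_\iota)$ converges in
$\mathcal H$ to some $e\ne0$. Then $d_\iota(\sigma_\iota+\sigma)\to\chi(\sigma)e$
for every $\sigma$. Parts (1) and (2) of the lemma provide equicontinuity, so all
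its statements pass to the limit function $\chi(\sigma)e$.

Fix $a_*\in\supp\mu$ and $b_*\in\supp\nu$, and put
\begin{equation*}
\alpha(x)=\chi([x]-[a_*],0,0),\qquad\beta(y)=\chi(0,[y]-[b_*],0).
\end{equation*}
These functions are holomorphic near $\cD_1$ and bounded by $1$ on it. Now
$|\chi|=1$ on the invertible elements of $\Sigma$. Hence $|\alpha|=1$ on
$\supp\mu$, $|\beta|=1$ on $\supp\nu$, and $|\chi([a_*],[b_*],1-\theta)|=1$.

By Lemma \ref{lem:linear}(2), the equations \eqref{eq:node} hold for some
$\lambda$, and $\chi(0,0,s)=e^{\lambda s}$. By Hopf's lemma, either $\lambda=0$
and $\alpha=\beta=1$, or $\lambda>0$ and both functions are nonconstant. Adding
the pair $(x,y)$ multiplies $\chi$ by $\rho\,\alpha(x)\beta(y)$, where $\rho$ is
a constant of modulus $e^{-\lambda(1-\theta)}$. Write $\alpha_0=\alpha(0)$ and
$\beta_0=\beta(0)$. Lemma \ref{lem:linear}(3), at a site with $s$ sufficiently
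negative, becomes
\begin{equation}\label{eq:disp}
\rho(\alpha-\alpha_0)(\beta-\beta_0)
=\frac{zfg}{1-zfg}(\rho\alpha\beta-1)(\rho\alpha_0\beta_0-1).
\end{equation}

Suppose that $\lambda=0$. Then \eqref{eq:disp} gives $z\rho=z$. By Lemma
\ref{lem:linear}(4) and (5), $e$ satisfies the hypotheses of Lemma
\ref{lem:rigid}. So $e=0$, a contradiction.

Suppose that $\lambda>0$. Then \eqref{eq:disp} forces $z>0$, so $\theta=0$ by
Lemma \ref{lem:peak}. Absorbing a phase in $\beta$, we may take
$\rho=e^{-\lambda}$. Solving \eqref{eq:disp} for $zfg$ gives
\begin{equation*}
zf(x)g(y)=\frac{\alpha(x)-\alpha_0}{1-\rho\beta_0\alpha(x)}\cdot
\frac{\rho(\beta(y)-\beta_0)}{1-\rho\alpha_0\beta(y)}.
\end{equation*}
So for some $C\ne0$, the M\"obius map
$\zeta\mapsto C(\zeta-\alpha_0)/(1-\rho\beta_0\zeta)$ sends $\alpha$ to $f$ and
$1/(\rho\beta)$ to $1/(zg)$. Its inverse is a map $\omega$ of the kind excluded
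by Proposition \ref{prop:node}.

Thus equality in (G4) is impossible too, and Theorem \ref{thm:zeros} is proved.
\qed

\section{Convergence of the HCIZ free energy}

\subsection{The topological expansion}
Let $\vec H_g(\alpha,\beta)$ be the monotone double Hurwitz numbers of
\cite{GGN}. They count certain walks of length $2g-2+\ell(\alpha)+\ell(\beta)$,
by transpositions, from the conjugacy class $\alpha$ of $S(d)$ to the class
$\beta$. For probability measures $\mu,\nu$ with moments $\phi_k,\psi_k$, put
$\phi_\alpha=\prod\phi_{\alpha_i}$, $\psi_\beta=\prod\psi_{\beta_j}$, and
\begin{equation*}
C_g(z;\mu,\nu)=\sum_{d\ge1}c_{g,d}z^d,\qquad
c_{g,d}=\frac1{d!}\sum_{\alpha,\beta\vdash d}(-1)^{\ell(\alpha)+\ell(\beta)}
\phi_\alpha\psi_\beta\vec H_g(\alpha,\beta).
\end{equation*}
Let $\mu_N,\nu_N$ be the empirical eigenvalue measures of $A_N,B_N$, and put
$P_d(\hbar;\mu,\nu)=\sum_{g\ge0}c_{g,d}\hbar^{2g}$. By \cite[Section 2.2]{GGN},
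the coefficient of $z^d$ in $F_N$ is $P_d(1/N;\mu_N,\nu_N)$ whenever $d\le N$.

\begin{theorem}\label{thm:expansion}
Let $M>0$. For $\mu,\nu$ supported in $\cD_M$, each series $C_g(z;\mu,\nu)$
converges in $|z|<1/(4M^2)$. For every integer $G\ge0$,
\begin{equation*}
F_N(z)=\sum_{g=0}^G\frac{C_g(z;\mu_N,\nu_N)}{N^{2g}}+O\Big(\frac1{N^{2G+2}}\Big)
\end{equation*}
as $N\to\infty$, uniformly on compact subsets of this disc and uniformly over
$\|A_N\|,\|B_N\|\le M$. If the moments of $\mu_N,\nu_N$ converge to those of
$\mu,\nu$, then $F_N(z)\to C_0(z;\mu,\nu)$ uniformly on compact subsets of the
disc.
\end{theorem}

\begin{proof}
We use the polynomial method of Chen, Garza-Vargas, Tropp and van Handel
\cite{CGTV}. It rests on Markov's inequality: a polynomial $Q$ of degree $D$ on
an interval of length $l$ satisfies $\sup|Q'|\le2D^2l^{-1}\sup|Q|$.

By scaling we take $M=1$. Fix $r<1/4$, and let $N\ge N_0$ as in Theorem
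\ref{thm:zeros}. Then $F_N$ is holomorphic on $D_r$ and, as observed in
\cite{GGN}, $\Re F_N(z)\le|z|$. By Carath\'eodory's inequality, the coefficient
of $z^d$ in $F_N$ has modulus at most $2r^{1-d}\le r^{-d}$.

We first extend this bound to all measures. Let $S$ be the supremum of
$|P_d(1/N;\mu,\nu)|$ over probability measures on $\cD_1$, where $N\ge96d^3$.
Only the first $d$ moments matter, so we may assume that $\mu$ and $\nu$ have at
most $2d+1$ atoms. Round their weights to obtain $N$-point empirical measures
$\mu',\nu'$. With $\epsilon=(2d+1)/N$, both $(\mu,\nu)$ and $(\mu',\nu')$ have
the form $(1-\epsilon)(\mu_0,\nu_0)+\epsilon(\mu_1,\nu_1)$, for probability
measures and with the same $(\mu_0,\nu_0)$. Along such a segment $P_d$ is a
polynomial of degree at most $2d$. Markov's inequality gives
$S\le r^{-d}+16d^2\epsilon S$, so $S\le2r^{-d}$.

There are at most $d!\,d^{2l}$ walks of length $l$ in $S(d)$, so
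$|c_{g,d}|\le2d\cdot d^{4g+4d}$. Hence the polynomial
$Q_d(\hbar)=\sum_{g\le d+G}c_{g,d}\hbar^{2g}$ satisfies
\begin{equation*}
|P_d(\hbar)-Q_d(\hbar)|\le4d\,(d^4\hbar)^{2G+2}\qquad
\text{for }0\le\hbar\le\frac1{2d^4}.
\end{equation*}
Put $N_d=100(d+G)^4+N_0$. Then $|Q_d(1/N)|\le3r^{-d}$ for all $N\ge N_d$. These
points are $N_d^{-2}$-dense in $[0,1/N_d]$, so Markov's inequality gives
$|Q_d|\le6r^{-d}$ on that interval. Repeated use of the inequality bounds the
first $2G+2$ derivatives of $Q_d$ there by $Cd^Cr^{-d}$, where $C$ depends only
on $r$ and $G$.

It follows that $|c_{g,d}|\le Cd^Cr^{-d}$ for $g\le G$. By Taylor's theorem, for
$N\ge N_d$,
\begin{equation*}
\Big|[z^d]F_N-\sum_{g=0}^G\frac{c_{g,d}}{N^{2g}}\Big|
\le\frac{Cd^Cr^{-d}}{N^{2G+2}},
\end{equation*}
with $c_{g,d}$ evaluated at $\mu_N,\nu_N$. After increasing $C$, this also holds
for $N_0\le N<N_d$, since each term on the left is at most $Cd^Cr^{-d}$ and
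$N_d$ is polynomial in $d$. Summing over $d$ proves the expansion on compact
subsets of $D_r$. The last assertion follows by dominated convergence.
\end{proof}

\subsection{Optimality of the constant}

\begin{proposition}\label{prop:sharp}
Let $A_N=B_N=\operatorname{diag}(1,-1,\dots,-1)$. Every disc centred at $1/4$
contains a zero of $I_N$ for all large $N$.
\end{proposition}

\begin{proof}
Here $\Tr(A_NUB_NU^{-1})=N-4+4|U_{11}|^2$. So $I_N$ has the same zeros as
\begin{equation*}
J_N(z)=(N-1)\int_0^1e^{4zNx}(1-x)^{N-2}\dd x.
\end{equation*}
For real $z$, $N^{-1}\log J_N(z)$ tends to $\max_{0\le x<1}(4zx+\log(1-x))$. This
limit is zero for $z\le1/4$ and positive for $z>1/4$. Suppose that a disc
centred at $1/4$ were zero-free for infinitely many $N$. Since
$N^{-1}\log|J_N(z)|\le4|z|$, the corresponding functions $N^{-1}\log J_N$ would
form a normal family, and the limit would be analytic at $1/4$.
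\end{proof}

The moments of these matrices converge. So the radius $1/4$ cannot be increased
in Theorem \ref{thm:zeros}, or in the statements about $F_N$ in Theorem
\ref{thm:expansion}.

\subsection{A conjecture}
Our proof of Theorem \ref{thm:zeros} uses compactness, and gives no value for
$N_0$. We expect that no restriction on $N$ is needed, but we have not proved
this.

\begin{conjecture}
For every $N\ge1$, $I_N(z)\ne0$ whenever $|z|\,\|A_N\|\,\|B_N\|\le1/4$.
\end{conjecture}

\end{document}
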